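# Purity and Betti numbers of Kontsevich spaces in positive genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** In positive genus the Kontsevich space $\overline{\mathcal M}_{g,n}(\mathbb P^r,d)$ is usually singular, with components of different dimensions. We prove that its rational cohomology is nevertheless pure for all $n,r,d$ when $g\le 2$, and that purity fails in every genus $g\ge3$. In genus one we determine all the cohomology groups, as Hodge structures with $S_n$-action. The proofs rest on a decomposition, valid in every positive genus, of the cohomology of stable maps into the cohomology of quasimap spaces.

## 1. Introduction

We work over $\mathbb C$, with rational coefficients and $r\ge1$.

### Previous results

In genus zero the Kontsevich space is smooth, and Getzler and Pandharipande computed its Betti numbers [GP]. Getzler computed those of $\overline{\mathcal M}_{1,n}$ [Ge1, Ge2]. In positive genus and degree, the best results I know are the following.

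* Kannan and Song computed the $S_n$-equivariant Euler characteristic of $\overline{\mathcal M}_{1,n}(\mathbb P^r,d)$ by torus localisation [KS1], and gave a graph-sum formula in every genus [KS2].
* They computed the virtual Hodge numbers of the open locus $\mathcal M_{g,n}(\mathbb P^r,d)$ for $g=1,2$ [KS3].
* Song found generators for the homology of the Vakil–Zinger desingularisation, and for the pure-weight part of the homology of $\overline{\mathcal M}_{1,n}(\mathbb P^r,d)$ [So].
* Cooper computed the Poincaré polynomials of some of the smooth spaces of genus one stable quotients [Co].

These results determine neither the Betti numbers of the Kontsevich space nor its weight filtration.

### New results

Call a separated Deligne–Mumford stack $Y$ *pure* if $H^i_c(Y)$ is pure of weight $i$ for all $i$.

**Theorem A.**

1. *If $g\le2$, then $\overline{\mathcal M}_{g,n}(\mathbb P^r,d)$ is pure for all $n,r,d$.*
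2. *For every $g\ge3$ there is an $N(g)$ such that $\overline{\mathcal M}_{g,n}(\mathbb P^r,d)$ is not pure whenever $r\ge1$, $d\ge2$ and $n+d\ge N(g)$.*

Thus for $g\le2$ the Hodge numbers equal the virtual Hodge numbers, and can be computed from any stratification.

The main tool is a decomposition indexed by forests. A *tree* is either a labelled leaf, or a root carrying a degree $e\ge0$, an unordered collection of $k\ge0$ trees, and an exponent $b$ with
$$1\le b\le (r+1)e+k-2 .$$
An *$n$-forest* $F$ is a finite unordered collection of trees whose leaves are labelled bijectively by $1,\dots,n$. Write $\pi_0F$ for its set of trees, and $e(F)$ and $b(F)$ for the sums of all its degrees and exponents. Let $Q_{g,A}(d)$ be the space of stable quasimaps to $\mathbb P^r$ with light markings indexed by $A$ (see §2).

**Theorem B.** *For every $g\ge1$ there is an $S_n$-equivariant isomorphism of mixed Hodge structures*
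$$H^i\big(\overline{\mathcal M}_{g,n}(\mathbb P^r,d)\big)\cong\bigoplus_F H^{i-2b(F)}\big(Q_{g,\pi_0F}(d-e(F))\big)^{\operatorname{Aut}F}(-b(F)),$$
*where $F$ runs over isomorphism classes of $n$-forests with $e(F)\le d$.*

Kannan and Song anticipated a comparison of stable maps and quasimaps in the Grothendieck group [KS1, §1.5]. Theorem B holds in each cohomological degree, although the spaces are singular. The degree zero comparison is in [KSY, Ki], and the genus zero wall-crossing is in [MM].

For the genus one formula we use power series in $q$ and the power sums $p_1,p_2,\dots$, with coefficients in $K_0(\mathrm{MHS})\otimes\mathbb Q$. Put $\mathbb L=[\mathbb Q(-1)]$ and $P=1+\mathbb L+\dots+\mathbb L^r$. Let $\psi_k$ send $\mathbb L,q,p_j$ to $\mathbb L^k,q^k,p_{jk}$. Let $\circ\,T$ denote the substitution $p_k\mapsto\psi_kT$, and let $h_k$ be the complete symmetric function. Define $T$, without constant term, by the recursion
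$$T=p_1+\sum_{\substack{k,e\ge0\\(r+1)e+k\ge3}}q^e\big(\mathbb L+\dots+\mathbb L^{(r+1)e+k-2}\big)\,h_k\circ T .$$

Let $\alpha,\beta$ be variables with $\alpha\beta=\mathbb L$. Define a $\mathbb Q[\mathbb L]$-linear functional on symmetric polynomials in $\alpha,\beta$ by
$$\int\frac{\alpha^{k+1}-\beta^{k+1}}{\alpha-\beta}=\begin{cases}\mathbb L&k=0,\\ 0&k\text{ odd},\\ -1-\mathsf S_{k+2}&k>0\text{ even}.\end{cases}$$
Here $\mathsf S_{k+2}$ is the Hodge structure of weight $k+1$ attached to cusp forms of weight $k+2$ for $SL_2(\mathbb Z)$. Set
$$\mathcal E=\exp\sum_{k\ge1}(1-\alpha^k)(1-\beta^k)\frac{p_k}k,\quad G=\exp\sum_{k\ge1}(\mathbb L^k-1)\frac{p_k}k,\quad \tilde G=\exp\sum_{k\ge1}(\mathbb L^k-(-1)^k)\frac{p_k}k,$$
$$u=\frac{qG}{1-\mathbb L^{r+1}q},\quad \tilde u=\frac{q\tilde G}{1-\mathbb L^{r+1}q},\quad z=\frac{G-1}{\mathbb L-1},\quad \tilde z=\frac{\tilde G-1}{\mathbb L+1},\quad v=\frac P{1-z},\quad \tilde v=\frac{P(1+\tilde z)}{1-\psi_2z}.$$
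With $\varphi$ Euler's function, put
$$\mathcal N(u,\tilde u;v,\tilde v)=-\frac12\sum_{k\ge1}\frac{\varphi(k)}k\log\big(1-\psi_k(uv)\big)+\frac{2\tilde u\tilde v+\tilde u^2\psi_2v+\tilde v^2\psi_2u}{4(1-\psi_2(uv))}.$$

**Theorem C.** *With $\operatorname{ch}_n$ the Frobenius characteristic,*
$$\sum_{n,d}q^d\sum_i(-1)^i\operatorname{ch}_nH^i\big(\overline{\mathcal M}_{1,n}(\mathbb P^r,d)\big)=\mathsf Q\circ T,$$
*where*
$$\mathsf Q=P\int\left(\frac{\mathcal E-1}{(1-\alpha)(1-\beta)}+\frac{q\,\mathcal E}{(1-q)(1-\mathbb L^{r+1}q)}\right)+P\,\mathcal N(z,\tilde z;1,1)+\mathcal N(u,\tilde u;v,\tilde v).$$
*The part of weight $i$ is $(-1)^iH^i$, so this determines every cohomology group. The even cohomology is of Tate type. The odd cohomology is a sum of Tate twists of the $\mathsf S_k$, and vanishes below degree $11$.*

For $n=0$ we obtain, for example:

| $(r,d)$ | $b_0,b_2,b_4,\dots$ | sum |
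|---|---|---|
| $(1,2)$ | 1, 3, 6, 5, 2 | 17 |
| $(1,3)$ | 1, 4, 11, 16, 14, 7, 2 | 55 |
| $(2,2)$ | 1, 4, 11, 18, 20, 14, 6, 1 | 75 |
| $(2,3)$ | 1, 5, 18, 45, 77, 95, 85, 54, 24, 7, 1 | 412 |

The odd Betti numbers vanish in these cases. The sums agree with the Euler characteristics found by a different method in [KS1].

**Corollary D.** *Let $\mathbb C^*$ act generically on $\mathbb P^r$. For $g\le2$, the equivariant cohomology of $\overline{\mathcal M}_{g,n}(\mathbb P^r,d)$ is free over $H^*(B\mathbb C^*)$ and injects into that of the fixed locus. In particular the space and its fixed locus have the same total Betti number. Freeness and injectivity fail in the range of Theorem A(2).*

We do not give a closed formula in genus two, and $N(g)$ is not made explicit.

## 2. Preliminaries

### Weights

We use mixed Hodge modules [Sa], extended to stacks in [Tu]. Functors are derived, and locally closed subsets carry the reduced structure. A *stratification* is a finite partition that can be ordered so that the unions of initial segments are closed. We use three standard facts.

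* **(W1)** The constant sheaf on a smooth stack has weight $0$. The property "weights $\ge0$" is local in the smooth topology. It is preserved by extensions, by $f_*$ and $f^!$, and by smooth pullback.
* **(W2)** If $U$ is open in a smooth stack $Y$, then $W_iH^i(Y)\to W_iH^i(U)$ is surjective.
* **(W3)** Suppose $\mathbb C^*$ contracts an affine variety $M$ onto its fixed locus, by $\kappa:M\to M_0$. Then $K|_{M_0}\cong\kappa_*K$ for every equivariant complex $K$.

Since $H^i_c$ always has weights $\le i$, a stack $Y$ is pure exactly when $R\Gamma_c(Y)$ has weights $\ge0$. Products and finite quotients of pure stacks are pure. So is a stack stratified by pure stacks.

Call a complex *lisse* if its cohomology sheaves are locally constant. Call a smooth Deligne–Mumford stack $Y$ *strongly pure* if $R\Gamma_c(Y,K)$ has weights $\ge0$ for every lisse $K$ of weights $\ge0$.

**Lemma 2.1.** *A smooth stack is strongly pure if it is stratified by strongly pure stacks. It is also strongly pure if it is smooth and proper, or an affine-space fibration, over a strongly pure stack.*

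*Proof.* On lisse complexes, $i^*=i^!(c)[2c]$ for a smooth substack of codimension $c$, and $p_!=p_*(-c)[-2c]$ for an $\mathbb A^c$-fibration. These functors, and smooth proper pushforward, therefore preserve lisse complexes of weights $\ge0$. ∎

**Lemma 2.2.** *Let $\mathbb C^*$ act on a complete scheme $\overline Y$. Let $Y\subset\overline Y$ be invariant and locally closed, with finite quotient singularities. Suppose that $Y^{\mathbb C^*}$ is complete and that $\lim_{\lambda\to0}\lambda y\in Y$ for all $y\in Y$. Then $Y$ is pure.*

*Proof.* We may assume that $Y$ is irreducible and dense. The equivariant Chow lemma [Su] and equivariant resolution give a smooth projective $V$ with an equivariant birational morphism to $\overline Y$. The preimage $V^\circ$ of $Y$ is open, and its fixed locus is a union of components of $V^{\mathbb C^*}$. Hence $V^\circ$ is the union of their attracting cells. By [BB] it is stratified by affine-space bundles over smooth projective varieties, so it is pure. By Poincaré duality, $H^*_c(Y)$ injects into $H^*_c(V^\circ)$. ∎

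### Quasimaps

A quasimap of degree $d$ consists of a connected nodal curve $C$, a line bundle $L$ of degree $d$, and $s\in H^0(L)^{r+1}$. The zeros of $s$, called *base points*, must be finite in number and avoid the nodes. We write $f$ for the induced rational map to $\mathbb P^r$.

We allow $h$ distinct smooth *heavy* points $y_j$ that are not base points. We also allow smooth *light* points $x_i$, $i\in A$. Light points avoid the heavy points, but may meet each other and the base points.

Let $Q_{g,h|A}(d)$ be the stack of such objects of genus $g$ with $\omega_C(\sum y_j)\otimes L(\sum x_i)^{\varepsilon}$ ample for all rational $\varepsilon>0$. It is a proper Deligne–Mumford stack [MOP, CKM, CK2]. We omit $h$ when $h=0$.

The same definition with $r=0$ gives a smooth stack $\mathcal H$ of marked curves with an effective divisor $D$. Its coarse space is the quotient of a Hassett space by $S_d$, so it is projective [Ha]. For $d=0$ we write $\mathcal H=\overline{\mathcal M}_{g,h|A}$.

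After a linear change of coordinates, any quasimap has $s_0$ not identically zero and nonzero at all nodes and heavy points. On this open *chart*, quasimaps are the same as
$$(C,D)\in\mathcal H\quad\text{together with}\quad f\in H^0(C,\mathcal O(D))^r. \tag{2.1}$$
The charts are affine over $\mathcal H$, so the coarse space of $Q_{g,h|A}(d)$ is a scheme.

We write $\mathfrak M$ for the smooth Artin stack of marked nodal curves with a degree assigned to each component [Cos], subject to whichever ampleness condition is in force.

## 3. Proof of Theorem B

Fix $g\ge1$. Give the elements of $A$ positive integer masses $a_i\le m$. The *mass* of a smooth point $x$ is $2\operatorname{ord}_xs+\sum_{x_i=x}a_i$. The mass of a subcurve is the degree on it of $M=L^2(\sum a_ix_i)$.

Let $Q^m_A(d)$ be the stack on which every point has mass $\le m$ and $\omega_C^m\otimes M$ is ample. This is the stack of $1/m$-stable quasimaps to $[\mathbb C^{r+1}/\mathbb C^*]\times[\mathbb C/\mathbb C^*]^A$ for the character $(2,(a_i))$. It is proper and Deligne–Mumford by [CKM, §7.1]. If all $a_i=1$, then $Q^1_A(d)$ is the Kontsevich space. If $m\ge2d+\sum a_i$, then $Q^m_A(d)=Q_{g,A}(d)$.

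### One wall

Let $m\ge2$ and suppose all $a_i\le m-1$. In $Q^{m-1}_A(d)$ every rational tail has mass $\ge m$. Call those of mass exactly $m$ *critical*. They are irreducible, and they are pairwise disjoint because $g\ge1$. They are exactly the components on which $\omega^m\otimes M$ has degree zero.

Contracting each critical tail of degree $e$ to a base point of order $e$ defines a morphism
$$c:Q^{m-1}_A(d)\longrightarrow Q^m_A(d).$$
In families this is the usual construction [Ha, To, CK1]. The critical tails of degree $e$ sweep out a Cartier divisor $\mathcal T_e$ in the universal curve over $\mathfrak M$. The bundle $L(\sum e\mathcal T_e)$ and its sections descend to the contracted curve.

The *type* $(I,e)$ of a critical tail, or of a point of mass $m$, records its markings and its degree or base order. Put $N(I,e)=(r+1)e+|I|-2$.

**Lemma 3.1.** *Let $y\in Q^m_A(d)$, and let $\Sigma$ be its set of points of mass $m$. Then*
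$$H^*(c^{-1}(y))=\bigotimes_{x\in\Sigma}\mathbb Q[\ell_x]/(\ell_x^{N(I_x,e_x)+1}),$$
*where $\ell_x$ is the first Chern class of the line bundle that smooths the node over $x$.*

*Proof.* A point of the fibre is an independent choice, for each $x\in\Sigma$, of a tail $(\mathbb P^1,\infty)$ of the type $(I,e)$ of $x$. Its value at $\infty$ must be the limit of $f$ at $x$, and its mass must not be concentrated at one point.

Take this value to be $[1:0:\dots:0]$. The tail is then given by a monic polynomial $s_0$ of degree $e$, polynomials $s_1,\dots,s_r$ of degree $<e$, and $|I|$ points of $\mathbb A^1$, modulo the affine group. Use translations to make the sum of the markings and the roots of $s_0$ equal to zero. What remains is a vector space of dimension $N(I,e)+1$ on which $\mathbb C^*$ acts with positive weights. Only the origin is excluded.

So the fibre has the cohomology of a product of weighted projective spaces. The smoothing line is associated with a nontrivial character of $\mathbb C^*$, so its class generates the cohomology of the corresponding factor. ∎

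A *datum of length $k$* is a sequence $\delta=(I_j,e_j,b_j)_{j=1}^k$ such that:

* the $(I_j,e_j)$ are types of mass $m$, with the $I_j$ disjoint;
* $1\le b_j\le N(I_j,e_j)$;
* $e(\delta)=\sum e_j$ is at most $d$.

Put $b(\delta)=\sum b_j$. Form $A_\delta$ from $A$ by replacing each $I_j$ with one new marking of mass $m$. There is a finite map
$$\nu_\delta:Q^m_{A_\delta}(d-e(\delta))\longrightarrow Q^m_A(d),$$
which places the markings $I_j$ and a base point of order $e_j$ at the $j$th new marking. Its fibre over $y$ is the set of ordered $k$-tuples of distinct points of $\Sigma$ of the prescribed types.

**Proposition 3.2.** *There is an isomorphism, natural in $A$,*
$$\bigoplus_{k\ge0}\Big(\bigoplus_{\delta\text{ of length }k}\nu_{\delta*}\mathbb Q(-b(\delta))[-2b(\delta)]\Big)^{S_k}\xrightarrow{\ \sim\ }c_*\mathbb Q .$$

*Proof.* Let $D_\delta$ parametrise objects of $Q^{m-1}_A(d)$ with $k$ distinct ordered critical tails of the prescribed types. The map $\iota:D_\delta\to Q^{m-1}_A(d)$ is the base change of a finite unramified map $\mathfrak D_\delta\to\mathfrak M$ of *smooth* stacks. That map has codimension $k$, and its normal bundle is the sum of the $k$ smoothing lines. Pulling back its Gysin morphism gives
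$$\iota_*\mathbb Q(-k)[-2k]\longrightarrow\mathbb Q .$$
This requires no smoothness or transversality of $Q^{m-1}_A(d)$.

Cutting off the chosen tails and contracting the other critical tails gives $p:D_\delta\to Q^m_{A_\delta}(d-e(\delta))$, with $\nu_\delta p=c\iota$. Compose $p^*$, multiplication by $\prod_j\ell_j^{b_j-1}$, and the Gysin morphism. We obtain
$$\nu_{\delta*}\mathbb Q(-b(\delta))[-2b(\delta)]\longrightarrow c_*\mathbb Q .$$
The sum of these maps is the map in the statement. We check that it is an isomorphism on the stalk at $y$.

The preimage of $c^{-1}(y)$ in $D_\delta$ is a disjoint union of copies of $c^{-1}(y)$, indexed by the tuples $(x_1,\dots,x_k)\in\nu_\delta^{-1}(y)$. On each copy the Gysin morphism is multiplication by the Euler class $\prod\ell_{x_j}$. So the tuple maps to $\prod\ell_{x_j}^{b_j}$. Up to reordering, each element of the monomial basis of Lemma 3.1 arises exactly once. ∎

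### All walls

Define the mass of a tree as its number of leaves plus twice its total degree. A tree has strictly larger mass than each tree attached to its root. We claim that for all $m\ge1$,
$$H^i\big(\overline{\mathcal M}_{g,n}(\mathbb P^r,d)\big)\cong\bigoplus_F H^{i-2b(F)}\big(Q^m_{\pi_0F}(d-e(F))\big)^{\operatorname{Aut}F}(-b(F)),$$
where $F$ runs over the forests whose trees have mass $\le m$.

For $m=1$ the only forest consists of $n$ leaves, and the claim is a tautology. For the inductive step, apply Proposition 3.2 with $A=\pi_0F$. A datum groups some of the trees under new roots, creating trees of mass $m$. Every forest $F'$ with masses $\le m$ arises from a unique $F$ in this way. The data producing $F'$ form one orbit of $\operatorname{Aut}F\times S_k$, with stabiliser $\operatorname{Aut}F'$. This proves the claim.

Taking $m\ge n+2d$ gives Theorem B. ∎

## 4. Genus one

### Purity

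A curve in $Q_{1,A}(d)$ is smooth or a cycle of rational curves, so its dualising sheaf is trivial. If $d>0$, then $H^1(L)=H^0(L^{-1})^\vee=0$. As in [MOP], $Q_{1,A}(d)$ is therefore open in a vector bundle over the smooth Picard stack. If $d=0$, it is $\overline{\mathcal M}_{1,0|A}\times\mathbb P^r$.

So $Q_{1,A}(d)$ is always smooth and proper, and Theorem B gives Theorem A(1) for $g=1$. For $g=0$ the Kontsevich space is itself smooth.

### Proof of Theorem C

The series $T$ enumerates trees, each weighted by $q^e\mathbb L^b$ for its total degree $e$ and total exponent $b$. By Theorem B it suffices to show that $\mathsf Q$ is the generating series of the $S_n$-equivariant Serre characteristics $\sum(-1)^i[H^i_c]$ of the $Q_{1,[n]}(d)$. These are additive, so we treat smooth curves and cycles separately.

*Smooth curves.* Regard $\alpha+\beta$ as the class of the local system $\mathbb V=H^1(E)$ on $\mathcal M_{1,1}$. By Eichler–Shimura theory, $\int$ is the compactly supported Serre characteristic on $\mathcal M_{1,1}$; see [Ge2]. The series $\mathcal E$ is the generating series for the cohomology of the fibres $E^n$.

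For $d=0$ the fibre is $\mathbb P^r\times E^n/E$. This gives the first term of the integrand.

For $d>0$, choose an origin with $L\cong\mathcal O(d\cdot0)$. The fibre is $(\mathbb P^{(r+1)d-1}\times E^n)/E[d]$, and $E[d]$ acts trivially on cohomology. This gives the second term, because
$$\sum_{d\ge1}q^d[\mathbb P^{(r+1)d-1}]=\frac{Pq}{(1-q)(1-\mathbb L^{r+1}q)}.$$

*Cycles.* We use dihedral enumeration, as in [Pe, KS1]. Orient the cycle, number its components, and fix the values of $f$ at the nodes.

A component of degree $e>0$ with $k$ markings contributes $(\mathbb A^{(r+1)(e-1)}\times\mathbb G_m^k)/\mu_e$. Indeed, rescaling $L$ and the coordinate normalises the two extreme coefficients of $s$. A component of degree zero contributes $\mathbb G_m^k/\mathbb G_m$ with $k\ge1$, and forces the values at its two ends to agree. The values range over a product of projective spaces. This is simply connected, so the equivariant Serre characteristics multiply.

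The generating series of the two kinds of component are $u$ and $z$. Reversing a component inverts $\mathbb G_m$, which acts by $-1$ on $H^1_c(\mathbb G_m)$. So the series of traces of the reversal are $\tilde u$ and $\tilde z$. A possibly empty chain of degree zero components, together with its value in $\mathbb P^r$, has series $v$ and reversal trace $\tilde v$.

A cycle of positive degree alternates between $j\ge1$ components of positive degree and $j$ such chains. Average over the dihedral group of order $2j$ and sum over $j$. The rotations give the logarithmic term of $\mathcal N(u,\tilde u;v,\tilde v)$. A reflection reverses one component and one chain, or two components, or two chains, and exchanges the other pieces in pairs. These three cases give the second term of $\mathcal N$. Cycles of degree zero give $P\,\mathcal N(z,\tilde z;1,1)$ in the same way.

This proves the formula. Its coefficients are $\mathbb Q[\mathbb L]$-linear combinations of $1$ and the $\mathsf S_k$. The remaining assertions follow from purity, semisimplicity of polarisable Hodge structures, and $\mathsf S_k=0$ for $k<12$. ∎

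## 5. Genus two

By Theorem B we must prove that $X=Q_{2,A}(d)$ is pure. For $d=0$ it is smooth, so assume $d\ge1$. Now $X$ is in general singular and reducible.

We define closed subsets $Z\subset X'\subset X$ and show that
$$R\Gamma_c(X\setminus X'),\qquad R\Gamma(X'\setminus Z),\qquad R\Gamma_Z(X')$$
all have weights $\ge0$. The last two statements imply that $X'$ is pure, and the first then implies that $X$ is pure. For $d=1$ the space $X'$ is smooth, and only the first statement is needed.

Local equations of the kind used below go back to Hu–Li [HL] and Hu–Li–Niu [HLN]. We derive the ones we need.

### 5.1. Chains

The stack $W=Q_{0,2|J}(d)$ is smooth and proper. Its curves are chains with ends $y_1,y_2$.

The residue at $y_1$ trivialises $\omega(y_1+y_2)$. Since $H^1(\mathcal O)=0$, the bundle $L$ has a unique relative logarithmic connection with residue zero at $y_1$. This is an endomorphism of $\pi_*L$ with eigenvalues $0,\dots,d$; on a smooth fibre it is $z\,d/dz$.

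So $\pi_*L$ splits canonically into $d+1$ line bundles, and $s$ has vector coefficients $a_0,\dots,a_d$. On a component of degree $e$ preceded by total degree $k$, we have $s=a_k+a_{k+1}z+\dots+a_{k+e}z^e$. In particular $GL_{r+1}^{\,d+1}$ acts on $W$, with one factor for each coefficient.

**Lemma 5.1.** *Let $d\ge2$. Inside the open subset of $W$ where both end components have positive degree, each of the following loci is stratified by strongly pure stacks:*

* *(a) $df(y_1)\ne0$ and $df(y_2)\ne0$;*
* *(b) $f(y_1)=f(y_2)$, and exactly one of the $df(y_i)$ is nonzero;*
* *(c) $f(y_1)=f(y_2)$, and the $df(y_i)$ are nonzero and proportional;*
* *(d) $f(y_1)=f(y_2)$, and the $df(y_i)$ are linearly independent.*

*Proof.* In this open subset, let $W_{ij}$ be the locus where $i$ and $j$ are the least and greatest $k\in[1,d-1]$ with $a_k\ne0$. It is open in a vector bundle over a smooth stack, so it is smooth. The $W_{ij}$ stratify a set containing all four loci.

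Let $\lambda\in\mathbb C^*$ scale $a_0$ and $a_d$. As $\lambda\to0$, every point of $W_{ij}$ has a limit in $W_{ij}$. The end components of the limit are unmarked and carry $a_0+a_iz^i$ and $a_j+a_dz^{d-j}$. Its middle part is an arbitrary stable chain of degree $j-i$, reduced to a point if $i=j$ and $J=\emptyset$. Thus the fixed locus $F_{ij}$ is connected and proper. By the Białynicki-Birula theorem for smooth Deligne–Mumford stacks [AHR, §5], $F_{ij}$ is smooth and $W_{ij}\to F_{ij}$ is an affine-space fibration.

The points $P_k=[a_k]$, for $k\in\{0,i,j,d\}$, define a proper map from $F_{ij}$ to a product of copies of $\mathbb P^r$. It is smooth, because $GL_{r+1}^{\,d+1}$ acts transitively on the target.

We have $df(y_1)\neq0$ exactly when $i=1$ and $P_1\ne P_0$. The derivative then points along the line $\overline{P_0P_1}$. The same holds at the other end. So each locus meets $W_{ij}$ in the preimage of a set of tuples $(P_k)$. For example, (c) is given by $P_d=P_0$, $P_1\ne P_0$ and $P_{d-1}\in\overline{P_0P_1}\setminus\{P_0\}$.

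In every case the points can be chosen successively, each in a difference $\mathbb P^a\setminus\mathbb P^b$ of linear spaces determined by the earlier points, where $b\ge-1$. A bundle of such differences is an affine-space bundle over a projective bundle. Lemma 2.1 finishes the proof. ∎

### 5.2. Null tails

A curve $C$ in $X$ has no rational tails. It is obtained from a stable genus two curve $\overline C$ by replacing nodes with chains. Every connected proper subcurve has genus at most one. If $\overline C$ has a separating node, then $C$ consists of two *cores* joined by a possibly empty chain. Each core is a smooth genus one curve or a cycle.

If one side of a separating node $\xi$ has degree zero, call that side $E_\xi$. A *null tail* is a maximal such $E_\xi$. There are at most two. Let $C'$ be the curve left after removing them. A null tail attached at $y\in C'$ is *active* if $df(y)\ne0$ on $C'$. Define
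$$X'=\{\text{quasimaps with no active tail}\}.$$

Work in a chart (2.1), étale locally on $\mathcal H$. The smoothing parameters of the nodes are part of a coordinate system on $\mathcal H$. Splitting off the constants identifies the chart with
$$\mathbb A^r\times\{\sigma\in(\pi_*\mathcal O_D(D))^r:\ \langle\sigma,\eta\rangle=0\text{ for all }\eta\in\pi_*\omega\}.$$
Here $\sigma$ is the principal part of $f$, and $\langle\sigma,\eta\rangle=\operatorname{Res}_D(\sigma\eta)\in\mathbb C^r$. The residue pairing between $\pi_*\mathcal O_D(D)$ and $\pi_*(\omega|_D)$ is perfect.

Let $\mathcal E_\xi$ be the divisor swept out by $E_\xi$ in the universal curve, and put $\tilde\omega=\omega(\sum\mathcal E_\xi)$. On each fibre, $\tilde\omega$ is trivial on the null tails. On $C'$ it equals $\omega_{C'}(2\sum y)$, the sum running over the attaching points.

If $\overline C$ has a separating node, choose a frame $\omega_1,\omega_2$ of $\pi_*\omega$, pulled back from a chart of $\overline{\mathcal M}_2$, such that over $\Delta_1$ the form $\omega_i$ is supported on the $i$th side. Let $\mu_i$ be the product of the parameters of the separating nodes whose $i$th side has degree zero. If there is no separating node, take any frame and $\mu_i=1$.

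The form $\omega_i$ vanishes on the opposite side of each of these nodes. So $\tilde\omega_i=\omega_i/\mu_i$ is a section of $\tilde\omega$. On a fibre where $\mu_i=0$, it is nonzero on the $i$th core and hence nowhere zero on the $i$th null tail. On the rest of the curve it therefore has a double pole at the attaching point $y$, and is otherwise a regular section of the dualising sheaf.

This has two consequences.

First, the $\tilde\omega_i|_{C'}$ are linearly independent on every fibre. They span a rank two bundle $\tilde{\mathbb E}$. It does not depend on the choice of frame, and it is pulled back from $\mathfrak M$.

Second, put $w_i=\langle\sigma,\tilde\omega_i\rangle$. Where $\mu_i=0$, the residue theorem for $(f-f(y))\tilde\omega_i$ shows that $w_i$ is a nonzero scalar multiple of $df(y)$. So locally
$$X=\{\mu_1w_1=\mu_2w_2=0\},\qquad X'=\{w_1=w_2=0\}. \tag{5.1}$$
In particular $X'$ is closed.

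**Proposition 5.2.** *$X\setminus X'$ is pure. If $d=1$, then $X'$ is smooth.*

*Proof for $d\ge2$.* Stratify by the number of active tails and by the sets of markings on them.

A stratum with two active tails is a finite quotient of $\overline{\mathcal M}_{1,1|I}\times\overline{\mathcal M}_{1,1|I'}\times Y$, where $Y$ is the locus (a) of Lemma 5.1. It is pure.

A stratum with one active tail is $\overline{\mathcal M}_{1,1|I}\times Y$, where $Y$ is closed in $\{df(y)\ne0\}\subset Q_{1,1|J}(d)$. Locally the stratum is $\{t_y=0,\ w_2=0,\ w_1\ne0\}$, with $t_y$ the parameter of the node $y$.

The form $\tilde\omega_2$ is nonzero at some point of $D$. If there is no second null tail, it is nowhere zero on the smooth points of the second core, which has positive degree. If there is one, it is nowhere zero on the smooth points of the adjacent rational component, which has positive degree. Hence $w_2=0$ imposes $r$ independent linear conditions, and $Y$ is smooth.

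The map $Y\to\mathbb P^r$ given by $f(y)$ is $GL_{r+1}$-equivariant, so it is trivial over each Schubert cell. It suffices to show that its smooth fibre $Y_0$ over $[1:0:\dots:0]$ is pure.

Let $\lambda\in\mathbb C^*$ scale $s_0$. Near $y$ we have $s=(1,z\,h(z))$ with $h(0)\ne0$. Rescale $z$ by $\lambda$ and let $\lambda\to0$. In the limit, $y$ lies on an unmarked rational component of degree one whose single node maps into $\{s_0=0\}$. So $df(y)\ne0$ in the limit, and the limit lies in $Y_0$.

Every fixed point of $Y_0$ has this form, and this form persists under specialisation. So the fixed locus is proper, and Lemma 2.2 applies to the coarse space of $Y_0$.

*Proof for $d=1$.* If $f$ is nonconstant, it embeds one rational component and contracts everything else. The complement of that component then consists of two null tails, both active. So $X'$ is the smooth locus $\mathbb P^r\times\mathcal H$ of constant quasimaps.

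Stratify $X\setminus X'$ by the sets of markings on the two cores. Each stratum is a finite quotient of $U_I\times U_{I'}\times Y$. Here $Y=\{f(y_1)\ne f(y_2)\}\subset Q_{0,2|J}(1)$. It is smooth and proper over $\mathbb P^r\times\mathbb P^r\setminus\Delta$, hence pure. The factor $U_I\subset\overline{\mathcal M}_{1,0|I\sqcup\{y\}}$ is the locus where no marking in $I$ equals $y$.

More generally, let $U_{I,J}\subset\overline{\mathcal M}_{1,0|I\sqcup J\sqcup\{y\}}$ be defined by the same condition on $I$. The forgetful map $U_{I,J\sqcup\{j\}}\to U_{I,J}$ is proper. It has the section $x_j=y$, whose complement is $U_{I\sqcup\{j\},J}$. So $H^*_c(U_{I\sqcup\{j\},J})$ is a direct summand of $H^*_c(U_{I,J\sqcup\{j\}})$. Since $U_{\emptyset,J}$ is smooth and proper, induction shows that $U_I$ is pure. ∎

From now on $d\ge2$.

### 5.3. Away from elliptic bridges

Let $Z$ be the locus where all the degree lies on the chain over one nonseparating node of $\overline C$. It is closed and contained in $X'$. Its curves are those of the form $C=E\cup R$, where:

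* $R$ is a chain whose end components have positive degree;
* $E$ is a connected genus one curve of degree zero, meeting $R$ in two nodes $y_1,y_2$.

Let $\mathcal H^\circ\subset\mathcal H$ be the complement of the corresponding locus. Consider the restriction map $\phi:\tilde{\mathbb E}\to\pi_*(\omega|_D)$.

**Lemma 5.3.** *If $0\ne\eta\in\ker\phi$ at a point of $\mathcal H^\circ$, then $d=2$ and $D$ is the divisor of $\eta$ as a section of $\tilde\omega$.*

*Proof.* If $\eta$ vanishes identically on no component of $C'$, this follows from $\deg\tilde\omega|_{C'}=2$.

Otherwise let $\Gamma$ be a connected component of the union of the components of $C'$ on which $\eta\not\equiv0$. Let $\hat\Gamma$ be $\Gamma$ together with the null tails attached to it. This is a proper subcurve of $C$. The form $\eta|_\Gamma$ is a section of $\omega_\Gamma(2\sum_{y\in\Gamma}y)$, which has degree $2g(\hat\Gamma)-2\le0$. Hence $\hat\Gamma$ has genus one and misses $D$.

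Let $E\supset\hat\Gamma$ be the maximal connected subcurve of degree zero. Its complement is either a genus one curve meeting $E$ once, or a chain meeting $E$ twice. The first case puts $\Gamma$ inside a null tail, contrary to $\Gamma\subset C'$. The second is excluded on $\mathcal H^\circ$. ∎

**Proposition 5.4.** *$R\Gamma(X'\setminus Z)$ has weights $\ge0$.*

*Proof.* If $d\ge3$, then $\phi$ is injective on every fibre over $\mathcal H^\circ$. By (5.1), $X'\setminus Z$ is smooth.

Let $d=2$, and let $\mathcal K\subset\mathcal H^\circ$ be the locus where $\phi$ has a kernel. By Lemma 5.3 the kernel is a line. The maps $D\mapsto\ker\phi$ and $\eta\mapsto\operatorname{div}\eta$ identify $\mathcal K$ with an open substack of the projective bundle $\mathbb P(\tilde{\mathbb E})\to\mathfrak M$. This substack is defined by requiring that $\eta$ be nonzero at the nodes and that $\tilde\omega$ have the assigned multidegree. So $\mathcal K$ is smooth.

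By (W2), $W_iH^i(\mathcal K)$ lies in the subring generated by $H^*(\mathfrak M)$ and $h=c_1(\mathcal O(1))$. On $\mathcal K$ there is an exact sequence
$$0\to\pi^*\mathcal O(-1)\to\tilde\omega\to\tilde\omega|_D\to0 .$$
Since $\chi(\mathcal O_C)=-1$, the class $c_1(\pi_*(\tilde\omega|_D))$ restricts to $-h$ plus a class from $\mathfrak M$. Therefore the image of $H^i(\mathcal H^\circ)$ contains $W_iH^i(\mathcal K)$.

Now $X'\setminus Z=U_1\cup U_2$, where $U_1=\mathbb P^r\times\mathcal H^\circ$ is the constant locus and $U_2$ is the closure of its complement. In each chart $U_2$ is a vector bundle over $\mathcal K$, so it is smooth. Also $U_1\cap U_2=\mathbb P^r\times\mathcal K$. We have shown that the cokernel of $H^{i-1}(U_1)\to H^{i-1}(U_1\cap U_2)$ has weights $\ge i$. The Mayer–Vietoris sequence finishes the proof. ∎

### 5.4. Along elliptic bridges

Fix a point $C=E\cup R$ of $Z$, with $R$ lying over the node $\nu$ of $\overline C$. In the full chain over $\nu$, consider the nodes from $y_i$ outwards, away from $R$. Let $\tau_i$ be the product of their parameters. Write $\tau_i=\beta_it_i$, where $t_i$ is the parameter of $y_i$. Let $B_0$ be the affine space whose coordinates are the parameters occurring in $\beta_1\beta_2$.

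Locally $Z=\{\tau_1=\tau_2=0\}$. Every degree zero component of the chain carries a marking. So the locus in $Z$ where the set of markings on $E$ is unchanged is $\{t_1=t_2=0\}$.

**Lemma 5.5.** *For $d\ge3$, étale locally $X'$ is smooth over*
$$M=\{\tau_1v_1+\tau_2v_2=0\}\subset B_0\times\mathbb A^2_{t_1,t_2}\times\mathbb A^r_{v_1}\times\mathbb A^r_{v_2}.$$
*For $d=2$ it is smooth over the linear section $v_2=-v_1$ of $M$. Along $Z$, the vector $v_i$ is a nonzero scalar multiple of $df(y_i)$.*

*Proof.* Choose a frame $\eta_0,\eta$ of $\tilde{\mathbb E}$ such that $\eta_0$ has nonzero residue at $\nu$. The function $\eta/\eta_0$ is regular near the chain. It descends to the stable model, whose local equation at $\nu$ is $z_1z_2=t$. After subtracting a multiple of $\eta_0$ from $\eta$, we have
$$\eta=(z_1u_1+z_2u_2)\,\eta_0 .$$

The $u_i$ are units, for the following reason. On the central fibre, $\eta$ has residue zero at $\nu$. If $\overline C$ has no separating node, $\eta$ is a nonzero section of the trivial dualising sheaf of the curve obtained by normalising $\nu$. Otherwise it is a differential on $\mathbb P^1$ with a single double pole. In both cases it is nonzero at the two points over $\nu$.

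The function $z_i/\tau_i$ is regular near $D$. On $R$ its only pole is a simple pole at $y_i$. Put $\theta_i=(z_i/\tau_i)u_i\eta_0|_D$ and $v_i=\langle\sigma,\theta_i\rangle$. The equations of $X'$ become
$$\langle\sigma,\eta_0\rangle=0,\qquad\tau_1v_1+\tau_2v_2=0 .$$
The residue theorem on $R$, applied to $(f-f(E))(z_i/\tau_i)u_i\eta_0$, identifies $v_i$ with a nonzero multiple of $df(y_i)$.

The functions $1,\ z_1/\tau_1,\ z_2/\tau_2$ form a basis of $H^0(R,\mathcal O(y_1+y_2))$. The kernel of restriction to $D$ is $H^0(R,\mathcal O(y_1+y_2-D))$. This bundle has degree $\le0$ on every component, and total degree $2-d$.

For $d\ge3$ the kernel is zero. So $\phi(\eta_0),\theta_1,\theta_2$ are independent, which gives the claim.

For $d=2$ the kernel is spanned by a function with poles at both ends. So $\phi(\eta_0),\theta_1$ is a frame, and $\theta_2$ is a unit times $\theta_1$ modulo $\phi(\eta_0)$. Rescale $t_2$ to make this unit $-1$. ∎

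**Proposition 5.6.** *$R\Gamma_Z(X')$ has weights $\ge0$.*

*Proof.* Let $i:Z\to X'$ be the inclusion and put $\mathcal G=i_*i^!\mathbb Q$. Since $Z$ is proper, it suffices to stratify $Z$ so that $R\Gamma_c(S,\mathcal G|_S)$ has weights $\ge0$ for every stratum $S$. We compute $\mathcal G$ on the models of Lemma 5.5.

*The closed stratum $Z_0=\{v_1=v_2=0\}$.* Scale $v_1$ and $v_2$. By (W3) and base change, $\mathcal G|_{Z_0}$ is locally a smooth pullback of the $!$-restriction of $\mathbb Q_{B_0\times\mathbb A^2}$ to $\{\tau_1=\tau_2=0\}$. This has weights $\ge0$. Since $Z_0$ is proper, so does $R\Gamma_c(Z_0,\mathcal G|_{Z_0})$.

*The other strata.* Stratify $Z\setminus Z_0$ by the set $I$ of markings on $E$ and by the conditions (b), (c), (d) of Lemma 5.1. After ordering $y_1,y_2$, a stratum becomes $B\times Y$, with $B=\overline{\mathcal M}_{1,2|I}$ and $Y$ as in that lemma. By Lemma 5.5, $Y$ is smooth, so it is strongly pure.

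We claim that $\mathcal G|_{B\times Y}$ has weights $\ge0$, and is lisse on the product of each boundary stratum of $B$ with $Y$. Granting this, its proper pushforward to $Y$ is lisse and has weights $\ge0$. Strong purity of $Y$ then completes the proof.

In case (d) the equations force $\tau_1=\tau_2=0$. So $X'=Z$ locally, and $\mathcal G=\mathbb Q$.

In cases (b) and (c) we may assume $v_1\neq0$. Choose coordinates on $\mathbb A^r$, depending on $v_1$, in which $v_1=(1,0)$ and $v_2=(-c,v')$. The model is then smooth over
$$M'=\{\tau_1=c\,\tau_2,\ \ \tau_2v'=0\},\qquad\text{with }Z=\{\tau_2=0\}.$$
When $d=2$, only case (c) occurs, with $c=1$ and $v'$ omitted.

In case (c), restrict to $c\ne0$ and scale $t_1,t_2,v'$ with weight one. This contracts the model onto the stratum $S=\{t_1=t_2=v'=0\}$. Over $S$,
$$M'\setminus Z\cong\{\beta_1\beta_2t_2\ne0\}\subset S\times\mathbb A^1_{t_2}.$$

In case (b), give $t_1$ weight two and $t_2,c,v'$ weight one. This contracts $M'$ onto the stratum $S=\{t_1=t_2=c=v'=0\}$. Over $S$,
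$$M'\setminus Z\cong\{\beta_2t_2\ne0\}\subset S\times\mathbb A^2_{t_1,t_2}.$$

In both cases $M'\setminus Z$ is isomorphic over $S$ to an open subset $V^\circ$ of a trivial vector bundle $\kappa:V\to S$. Let $i':V\setminus V^\circ\to V$ be the inclusion of the complement. By (W3),
$$\mathcal G|_S\cong\operatorname{Cone}\big(\mathbb Q_S\to(\kappa|_{V^\circ})_*\mathbb Q\big)[-1]\cong\kappa_*\,i'_*\,i'^{\,!}\,\mathbb Q_V .$$
Since $V$ is smooth, this has weights $\ge0$ by (W1). The description of $V^\circ$ shows that it is lisse over each coordinate stratum of $B_0$. The coordinates of $B_0$ are local equations of boundary divisors of $B$, so the claim follows. ∎

Propositions 5.2, 5.4 and 5.6 show that $X$ is pure. This completes the proof of Theorem A(1).

## 6. Failure of purity for $g\ge3$

The obstruction is cohomology of the hyperelliptic locus that does not extend to $\mathcal M_g$.

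Let $\pi:\mathcal C\to\mathcal M_g$ be the universal curve, $\mathbb V=R^1\pi_*\mathbb Q$, and $\lambda=\det\pi_*\omega$. Let $\mathrm{Hyp}\subset\mathcal M_g$ be the hyperelliptic locus. Its dimension is $p=2g-1$, which is less than $3g-3$. Put $\mathbb W=(\Lambda^g\mathbb V)^{\otimes k}$. It has weight $n_0=gk$, and its top Hodge bundle is $F^{n_0}=\lambda^k$.

**Lemma 6.1.** *For some $k\ge1$ there is a class $\gamma\in H^p_c(\mathrm{Hyp},\mathbb W)$ whose image $\bar\gamma\in H^p(\mathrm{Hyp},\mathbb W)$ is not restricted from $\mathcal M_g$.*

*Proof.* On a smooth base, the Hodge filtration is computed by the logarithmic de Rham complex of the canonical extension, whose Hodge spectral sequence degenerates [Sa]. The step $F^{n_0+p}$ of this complex starts in degree $p$. So $F^{n_0+p}H^p(-,\mathbb W)$ is the space of closed logarithmic $p$-forms with values in $\lambda^k$.

On $\mathcal M_g$, such a form is killed by the Higgs field. The coefficients of the Higgs field on $\lambda^k$ are the products $\omega_i\omega_j\in H^0(C,\omega_C^2)=T^*_C\mathcal M_g$, where $(\omega_i)$ is a basis of $H^0(\omega_C)$. By Noether's theorem they span the cotangent space at a nonhyperelliptic curve. So the form has zero wedge product with every $1$-form. As $p<3g-3$, it vanishes. Thus $F^{n_0+p}H^p(\mathcal M_g,\mathbb W)=0$.

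The closure $\overline{\mathrm{Hyp}}\subset\overline{\mathcal M}_g$ is smooth with normal crossings boundary $\partial$ [Cor]. The bundle $\lambda$ is big on it, because the Torelli map is generically finite. The generic automorphism acts trivially on $\Omega^p$ and on $\lambda^2$. Hence $\Omega^p_{\overline{\mathrm{Hyp}}}\otimes\lambda^k$ has a nonzero section for some even $k>0$.

This section is a form of top degree, so it is closed. It gives a nonzero class in $F^{n_0+p}H^p(\mathrm{Hyp},\mathbb W)$. The class lifts to $H^p_c$, because the logarithmic de Rham complex twisted by $\mathcal O(-\partial)$ computes compactly supported cohomology. By strictness of the Hodge filtration, it is not restricted from $\mathcal M_g$. This proves the lemma with complex coefficients, and hence with rational ones. ∎

Let $S=\operatorname{Sym}^2\mathcal C\to\mathcal M_g$. Let $K\subset S$ be the $\mathbb P^1$-fibration over $\mathrm{Hyp}$ formed by the divisors of the $g^1_2$. We use two standard facts. First, $H^*(\mathrm{Hyp})=H^*(\mathcal M_{0,2g+2})^{S_{2g+2}}=\mathbb Q$. Second, $H^*(\mathrm{Hyp},\mathbb V)=0$, since the hyperelliptic involution acts by $-1$.

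**Lemma 6.2.** *For $\xi\in H^*(S,\mathbb W)$, the fibre integral $\int_{K/\mathrm{Hyp}}\xi$ is restricted from $\mathcal M_g$.*

*Proof.* The graph $\Gamma\subset\mathcal C^2|_{\mathrm{Hyp}}$ of the involution is a double cover of $K$. On a fibre its class is
$$\zeta=\frac{K_1+K_2}{g-1}-[\Delta],$$
where $K_i$ is the canonical class of the $i$th factor. By the two facts above and the Leray spectral sequence, $H^2(\mathcal C^2|_{\mathrm{Hyp}})$ injects into $H^2$ of a fibre. So $[\Gamma]=\zeta$ over $\mathrm{Hyp}$. The class $\zeta$ is defined on all of $\mathcal C^2$, and therefore $2\int_{K/\mathrm{Hyp}}\xi$ is the restriction of $\int_{\mathcal C^2/\mathcal M_g}\xi\zeta$. ∎

**Proposition 6.3.** *$Q_{g,[n]}(2)$ is not pure for $n\ge n_0$.*

*Proof.* Let $X_0\subset Q_{g,\emptyset}(2)$ be the locus of smooth curves. It is the union of two closed subsets. The first is the constant locus $X_1=\mathbb P^r\times S$. The second is the locus $X_2$ where $L$ is the $g^1_2$, a $\mathbb P^{2r+1}$-fibration over $\mathrm{Hyp}$. Their intersection is $\mathbb P^r\times K$, embedded fibrewise in $X_2$ by the Segre map.

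Let $a$, $b$, $h$ be the degree two classes on $\mathbb P^r$, $K$, $X_2$ that restrict to hyperplane classes on fibres. Since $\mathrm{Hyp}$ is acyclic, $b^2=0$ and $h$ restricts to $a+b$.

Suppose $Q_{g,[n]}(2)$ is pure. For any open subset, the map $H^i_c\to H^i$ factors through $H^i(Q_{g,[n]}(2))$, so it kills $W_{i-1}$. Apply this to the open subset $X_0\times_{\mathcal M_g}\mathcal C^n$. Since $\mathbb W[-n_0]$ is a direct summand of the pushforward of $\mathbb Q$ from $\mathcal C^n$, the map
$$H^{p+3}_c(X_0,\mathbb W)\to H^{p+3}(X_0,\mathbb W)$$
kills all weights $\le p+2+n_0$.

The class $a\gamma\in H^{p+2}_c(X_1\cap X_2,\mathbb W)$ has weights $\le p+2+n_0$, and so does its Mayer–Vietoris boundary. Hence the boundary of $a\bar\gamma$ in ordinary cohomology is zero. So $a\bar\gamma$ is the sum of a class restricted from $X_1$ and a class restricted from $X_2$.

Expand classes on $\mathbb P^r\times K$ in the monomials $a^ib^j$, with coefficients in $H^*(\mathrm{Hyp},\mathbb W)$. Let $\Phi$ be the coefficient of $a$ minus the coefficient of $b$. Then:

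* $\Phi(a\bar\gamma)=\bar\gamma$.
* A class from $X_2$ is a polynomial in $a+b$, so $\Phi$ kills it.
* A class from $X_1$ has the form $\xi_0+a\xi_1+\cdots$ with $\xi_j\in H^*(S,\mathbb W)$. Its image under $\Phi$ is $\int_{K/\mathrm{Hyp}}(b\xi_1-\xi_0)$.

The class $b$ extends to $S$, as a multiple of a relatively ample class. So Lemma 6.2 shows that $\bar\gamma$ is restricted from $\mathcal M_g$. This contradicts Lemma 6.1. ∎

*Proof of Theorem A(2).* By Theorem B and Proposition 6.3, it suffices to find an $n$-forest with total degree $d-2$, at least $n_0$ trees, and no automorphisms.

If $n\ge n_0$, take $n$ leaves. If $d>2$, place one of them under a root of degree $d-2$ and exponent one.

If $d-2\ge2+3+\dots+(n_0+1)$, take $n$ leaves and $n_0$ childless roots of exponent one. Give these roots distinct degrees $\ge2$ summing to $d-2$.

One of the two cases applies once $n+d$ is large in terms of $n_0$, and $n_0$ depends only on $g$. ∎

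## 7. Proof of Corollary D

Let $Y$ be the Kontsevich space. If $Y$ is pure, the spectral sequence $H^*(B\mathbb C^*)\otimes H^*(Y)\Rightarrow H^*_{\mathbb C^*}(Y)$ degenerates for weight reasons. So $H^*_{\mathbb C^*}(Y)$ is free. The localisation theorem then gives injectivity and the equality of total Betti numbers.

Conversely, freeness and injectivity are equivalent by the localisation theorem. The fixed locus is pure, because the coarse spaces of its components are finite quotients of products of moduli spaces of stable curves [GrP]. If $H^*_{\mathbb C^*}(Y)$ is free, it is therefore pure, and it surjects onto $H^*(Y)$. So $Y$ is pure. Now apply Theorem A. ∎
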